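\documentclass[12pt]{amsart}
\usepackage[margin=2.0cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{cite}
\usepackage{enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\sfe}{S^{n-1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\qedsymbol}{Q.E.D.}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[The $L_p$ Minkowski problem in high dimensions]{Solvability and uniqueness in the $L_p$ Minkowski problem\\ for $-cn\le p<1$ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p<1$, the equation
\[
h^{1-p}\det(\nabla^2h+hI)=f\quad\text{on }S^{n-1}
\]
may have several solutions, and the solutions obtained by variational methods may vanish. We determine its positive solutions when $\Lambda^{-1}\le f\le\Lambda$ for an arbitrary $\Lambda$, the dimension is large in terms of $\Lambda$, and $-c(\Lambda)n\le p<1$. No symmetry is assumed. Let $\xi_f$ minimize $\int e^{-\xi\cdot u}f(u)\,du$. Up to a relative error $O(n^{-1/3})$ in the threshold, there is exactly one positive solution if $|\xi_f|<1-p$, and there is none if $|\xi_f|>1-p$. The result includes the logarithmic Minkowski problem, and extends to Orlicz functions comparable with $t^{1-p}$.
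\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a convex body in $\R^n$ with support function $h$. If $\partial K$ is $C^2$ with positive Gaussian curvature, then the surface area measure of $K$ has density $\det(\nabla^2h+hI)$ on $\sfe$. The classical Minkowski problem prescribes this density, and its answer has two parts (see Schneider \cite{SCH}): a positive function $f$ occurs if and only if $\int uf(u)\,du=o$, and then $K$ is unique up to translation.

The $L_p$ version of the problem, introduced by Lutwak \cite{Lut}, is the equation
\begin{equation}\label{Lp}
h^{1-p}\det(\nabla^2h+hI)=f .
\end{equation}
Throughout the paper $f$ is positive and H\"older continuous. A \emph{classical solution} is a $C^2$ solution with $h>0$ and $\nabla^2h+hI>0$. By Caffarelli \cite{Caf}, these are the same as the solutions in the Alexandrov sense with $o\in{\rm int}\,K$. The basic existence result for $-n<p<1$ is the following.

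\begin{theorem}[Chou and Wang \cite{CW}]\label{CWthm}
If $-n<p<1$, then \eqref{Lp} has a solution in the Alexandrov sense with $o\in K$. If $-n<p\le 2-n$, then it has a classical solution.
\end{theorem}

More general data were treated by Chen, Li, Zhu \cite{CLZ1,CLZ2} and Bianchi, B\"or\"oczky, Colesanti, Yang \cite{BBCY}, and the Orlicz version for $-n<p<0$ is due to Bianchi, B\"or\"oczky, Colesanti \cite{BBC}. We refer to Guang, Li, Wang \cite{GLW} for $p<-n$, and to Shan \cite{Shan} for discrete data.

For $2-n<p<1$, these results leave open the analogues of both parts of Minkowski's answer. First, the origin may lie on $\partial K$ even for smooth positive $f$ (see \cite{CW,BBCs}), and one would like to know which data admit a classical solution. Secondly, uniqueness fails in general (see \cite{CLZ1,CLZ2}, Jian, Lu, Wang \cite{JLW} and Milman \cite{MilS}).

Without restrictions on $K$, uniqueness was proved for constant $f$ by Brendle, Choi, Daskalopoulos \cite{BCD}. For $p\in[0,1)$ and $f$ sufficiently close to a constant, see Chen, Feng, Liu \cite{CFL} and B\"or\"oczky, Saroglou \cite{BS}. For $p\ge0$, the recent proofs of the logarithmic Brunn-Minkowski inequality by OpenAI \cite{OAI} and by Liu, Sun, Xiong \cite{LSX} settle uniqueness among bodies whose centroid is the origin. For $p<0$, Ivaki, Milman \cite{IM2} prove uniqueness among origin symmetric bodies if one solution has pinched principal curvatures.

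In this paper we answer both questions in high dimensions, for data that need be neither symmetric nor close to a constant. Let $\sigma$ be the uniform probability measure on $\sfe$, and let $\xi_f\in\R^n$ be the minimum point of the strictly convex and coercive function
\[
Z_f(\xi)=\int_{\sfe}e^{-\xi\cdot u}f(u)\,d\sigma(u).
\]
Minkowski's condition reads $\xi_f=o$. Its substitute for $p<1$ turns out to be $|\xi_f|<1-p$.

\begin{theorem}\label{main}
For every $\Lambda>1$ there exist $c,C,n_0>0$ with the following property. Let $n\ge n_0$ and $-cn\le p<1$, and let $f$ be a H\"older continuous function on $\sfe$ with $\Lambda^{-1}\le f\le\Lambda$.
\begin{enumerate}[(i)]
\item If $|\xi_f|\le(1-Cn^{-1/3})(1-p)$, then \eqref{Lp} has exactly one classical solution.
\item If $|\xi_f|\ge(1+Cn^{-1/3})(1-p)$, then \eqref{Lp} has no classical solution.
\item Every classical solution satisfies
\[
\Big|h(u)-1-\frac{\xi_f\cdot u}{1-p}\Big|\le Cn^{-1/3}\quad\text{for all }u\in\sfe .
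\]
\end{enumerate}
\end{theorem}

The constants do not depend on the modulus of continuity of $f$. The range of $p$ has the optimal order in $n$, since for $p=-n$ and constant $f$ there is a continuum of ellipsoids solving \eqref{Lp}. In case (ii), the origin necessarily lies on the boundary of the body in Theorem~\ref{CWthm}.

For instance, if $f(u)=e^{y\cdot u}$, then $\xi_f=y$. Hence, for fixed $|y|$ and large $n$, the logarithmic Minkowski problem ($p=0$) with this datum has a unique classical solution if $|y|<1$, and has none if $|y|>1$. Looking at all admissible data at once, we find a transition when $1-p$ is of order $\sqrt n$.

\begin{corollary}\label{cor}
Let $\Lambda$, $n$, $p$ and $f$ be as in Theorem~\ref{main}.
\begin{enumerate}[(i)]
\item If $\int uf\,d\sigma=o$, or if $1-p\ge2\Lambda^2\sqrt n$, then \eqref{Lp} has exactly one classical solution. It is invariant under every subgroup of $O(n)$ that preserves $f$. In particular, it is even if $f$ is even.
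\item There is $c'=c'(\Lambda)>0$ such that if $1-p\le c'\sqrt n$, then \eqref{Lp} has no classical solution for some smooth $f$ with $\Lambda^{-1}\le f\le\Lambda$.
\end{enumerate}
\end{corollary}

The same argument applies to the Orlicz equation studied in \cite{BBC},
\begin{equation}\label{Orlicz}
\varphi(h)\det(\nabla^2h+hI)=f,
\end{equation}
if $\varphi$ is comparable with a power. We assume that $\Phi=\log\varphi$ is $C^2$ on $(0,\infty)$, that $\Phi(1)=0$ and $\Phi'(1)=1-p$, and that for all $s>0$,
\begin{equation}\label{phicond}
\Lambda^{-1}\le\frac{\varphi(s)}{s^{1-p}}\le\Lambda,\qquad 0<s\Phi'(s)\le\Lambda(1-p),\qquad s^2|\Phi''(s)|\le\Lambda(1-p).
\end{equation}

\begin{theorem}\label{mainO}
If $\varphi$ satisfies these conditions, then Theorem~\ref{main} holds with \eqref{Orlicz} in place of \eqref{Lp}.
\end{theorem}

Theorem~\ref{main} is the case $\varphi(s)=s^{1-p}$. We make no claim about existence or uniqueness in the window between (i) and (ii), or about the number of solutions with $o\in\partial K$.

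Section~\ref{secsketch} outlines the argument and the contents of the remaining sections.

\section{Notation}

We write $B^n$ for the unit ball and $|K|$ for volume. The operators $\nabla$ and $\Delta$ are spherical, while $D$ is the Euclidean derivative. The norm of $L_s(\sigma)$ is $\|\cdot\|_s$, and we set
\[
d=n-1,\qquad q=1-p,\qquad \kappa=q/d .
\]
The letters $c,C$ denote positive constants depending only on $\Lambda$, which may change from line to line. We always assume $n\ge n_0$ and $0<\kappa\le\kappa_0\le1/20$. During the proof, $n_0$ is increased and $\kappa_0$ is decreased finitely many times in terms of $\Lambda$, and this does not affect the constants already chosen.

Let $K$ be a convex body of class $C^2_+$ with $o\in{\rm int}\,K$ and support function $h$. We put
\[
A=\nabla^2h+hI,\qquad X=Dh=hu+\nabla h,\qquad dS=\det A\,d\sigma,
\]
and recall that $\int u\,dS=o$. Let $v_j=V(K[j],B^n[n-j])/|B^n|$ be the normalized mixed volumes. Thus $v_1=\int h\,d\sigma$, the total mass $|S|$ of $S$ is $v_{n-1}$, and $V:=v_n=\int h\,dS$. We set $r=V^{1/n}$ and $\rho=V/|S|$. The Alexandrov-Fenchel inequality gives
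\begin{equation}\label{AF}
\rho\le r\qquad\text{and}\qquad V\ge\rho^{\,n-j}v_j .
\end{equation}
We use the probability measures $\bar S=S/|S|$ and $d\bar V=h\,dS/V$.

Let $x_0$ be the centroid of $K$, and write $x_0=ae$ with $a\ge0$ and $e\in\sfe$. Put $t=t(u)=e\cdot u$. The support function of $L=K-x_0$ is $g=h-at$, and the Blaschke-Santal\'o inequality states that
\begin{equation}\label{BSa}
\int g^{-n}\,d\sigma\le 1/V .
\end{equation}

If $\mu$ is a probability measure with density $\mu'=d\mu/d\sigma$, then $\Ent(\mu)=\int\log\mu'\,d\mu$. We have $\int\log_+\mu'\,d\mu\le\Ent(\mu)+1$, and
\begin{equation}\label{ent}
\int F\,d\mu\le\Ent(\mu)+\log\int e^F d\sigma,\qquad\text{hence}\qquad \sigma(G)\ge e^{-(1+\Ent(\mu))/\mu(G)}
\end{equation}
for Borel functions $F$ and Borel sets $G$.

Finally we list some standard facts about $\sigma$ (see \cite{AGM,BGL}). The Poincar\'e, logarithmic Sobolev and Cheeger inequalities are
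\[
\Var_\sigma F\le\frac1d\|\nabla F\|_2^2,\qquad \Ent\Big(\frac{F^2\sigma}{\|F\|_2^2}\Big)\le\frac2d\,\frac{\|\nabla F\|_2^2}{\|F\|_2^2},\qquad \|F-{\rm med}\,F\|_1\le\frac C{\sqrt n}\|\nabla F\|_1 .
\]
The semigroup $P_\tau=e^{\tau\Delta/d}$ is hypercontractive: if $e^{2\tau}=2$ and $s>1$, then $\|P_\tau F\|_{2s-1}\le\|F\|_s$. If $F$ is $1$-Lipschitz, then $\sigma(F\ge\int F d\sigma+s)\le e^{-ds^2/2}$. In addition,
\begin{equation}\label{lin}
\int e^{nt^2/4}d\sigma\le2,\qquad \|t\|_s\le C\sqrt{s/n},\qquad \int e^{y\cdot u}d\sigma\le e^{|y|^2/(2n)} .
\end{equation}

\section{Sketch of the proof of Theorem~\ref{main}}\label{secsketch}

We count the solutions by deforming $f$ to a constant. This requires an a priori estimate for all classical solutions, and the invertibility of the linearized equation at each of them. Since $f$ is only controlled in $L_\infty$, no bound on the individual principal curvatures is available.

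The first task is to exclude long or thin bodies. Following Ivaki, Milman \cite{IM1}, we insert the coordinates of $X$ into the local Brunn-Minkowski inequality; Hu, Ivaki \cite{HI} applied this device to densities near a constant. We compare $f$ with its bounds only after subtracting from $\tr A$ the lower bound given by the arithmetic-geometric mean inequality. Together with \eqref{BSa}, this bounds $\nabla g$ in terms of $\Ent(\bar S)$. The logarithmic Sobolev inequality gives a bound in the other direction, and for small $\kappa$ the two estimates yield $\Ent(\bar S)\le C$.

Next, $g$ is a subsolution of a linear equation. So is the support function of the polar of $L$, provided that the set where $h$ is small carries very little surface area. Here it is essential that the solution is classical. Hypercontractivity then shows that $L$ is close to $B^n$, and the identity $\int u\,dS=o$ locates $x_0$ near $\xi_f/q$. The criterion $|\xi_f|<q$ says that the ball $x_0+B^n$ contains the origin.

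Finally, the same estimates show that the normal and the radial directions of $L$ differ by about $n^{-1/2}$, with Gaussian tails. Starting from Reilly's formula, as in Kolesnikov, Milman \cite{KM}, we deduce from this first order information that the second variation of the volume has a gap of order $n$.

Section~\ref{secprel} contains two preparatory lemmas. The three steps above are carried out in Sections~\ref{secent}, \ref{secball} and \ref{secgap}, and the theorems are proved in Section~\ref{secproof}.

\section{Some preliminary estimates}\label{secprel}

In Sections~\ref{secprel}--\ref{secball}, $K$ is a convex body of class $C^2_+$ with $o\in{\rm int}\,K$ such that
\begin{equation}\label{pinch}
\det A=f\,h^{-q}\qquad\text{with}\qquad 1\le f\le\Lambda .
\end{equation}

\begin{lemma}\label{small}
There is an absolute constant $s_0\in(0,e^{-32})$ such that
\[
\int_{\{h\le s\}}h^{-k}\,d\sigma\le s^{d/8}\qquad\text{for $0<s\le s_0$ and $0\le k\le d/4$.}
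\]
\end{lemma}
\begin{proof}
By summation over dyadic levels, it suffices to show that $\sigma(h\le s)\le(C_0s)^{d/2}$ for $s\le1/2$, with $C_0$ absolute. Fix $w\in\sfe$, and put $\psi(y)=h(w+y)$ for $y\in w^\bot$. On the convex set $\Omega=\{|y|\le1,\ \psi\le2s\}$ we have
\[
\det D^2\psi=(1+|y|^2)^{-(n+1)/2}\det A\ge2^{-(n+1)/2}.
\]
Suppose $|\Omega|>0$, let $y_0$ be the centroid of $\Omega$, and let $\Omega'=\frac12(\Omega+y_0)$. If $y\in\Omega'$ and $z\in\Omega-y_0$, then $y+z/2\in\Omega$, and so $D\psi(y)\cdot z\le4s$. Thus the injective map $D\psi$ sends $\Omega'$ into $4s$ times the polar of $\Omega-y_0$. The Blaschke-Santal\'o inequality in $w^\bot$ gives
\[
2^{-(n+1)/2}\,2^{-d}|\Omega|\le(4s)^d|B^d|^2/|\Omega| .
\]
Hence the part of $\{h\le s\}$ within angle $\pi/4$ of $w$ has measure at most $(32s)^{d/2}$. We conclude by averaging over $w$, as such a cap has measure at least $c_0^d$ for an absolute $c_0>0$.
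\end{proof}

The next lemma will be applied both to $L$ and to its polar. We set $\varepsilon_0=2^{-12}$.

\begin{lemma}\label{hyper}
Let $\psi\in C^2(\sfe)$ be the support function of a convex body containing $o$, and let $T\ge1$. Assume that $\sigma(\psi>1+T/n)\le\varepsilon_0$, and that
\[
\tfrac1d\Delta\psi+(1+\kappa)(\psi-1)\ge-F,
\]
where $F\ge0$ and $\|F\|_s\le T\sqrt s/n$ for $2\le s\le20n$. Then $\psi\le1+C_Tn^{-1/3}$ and $\int\psi^{2n}d\sigma\le C_T$, where $C_T$ depends only on $T$.
\end{lemma}
\begin{proof}
The function $\chi=(\psi-1-T/n)_+$ satisfies $\frac1d\Delta\chi+\frac54\chi\ge-F_1$ in the sense of distributions, where $F_1=F+2T/n$. Therefore
\[
\chi\le e^{5\tau/4}P_\tau\chi+\int_0^\tau e^{5\theta/4}P_\theta F_1\,d\theta .
\]
Taking $e^{2\tau}=2$, we obtain
\[
\|\chi\|_{2s-1}\le2^{5/8}\|\chi\|_s+\|F_1\|_{2s-1}.
\]
Since $\|\chi\|_{3/2}\le\varepsilon_0^{1/6}\|\chi\|_2$, the case $s=3/2$ gives $\|\chi\|_2\le2\|F_1\|_2$. Iterating along $s=2^j+1$, we deduce that $\|\chi\|_s\le C_Ts^{5/8}/n$ for $2\le s\le10n$.

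Let $\psi(u_0)=1+\eta$ be the maximum of $\psi$. We may assume $\eta\ge4T/n$. As $\psi(u)\ge(1+\eta)\,u\cdot u_0$, we have $\chi\ge\eta/4$ on a cap of measure at least $(c\min\{\eta,1\})^{n/2}$. The case $s=10n$ now gives $\eta\min\{\eta,1\}^{1/20}\le C_Tn^{-3/8}$, and hence $\eta\le C_Tn^{-1/3}$. It follows that $\|n\chi\|_s\le C_Ts^{2/3}$ for all $s\ge2$, and so $\int e^{2n\chi}d\sigma\le C_T$.
\end{proof}

\section{The entropy of the surface area measure}\label{secent}

We write $\mathcal E=1+\Ent(\bar S)$ and $b=qa/\sqrt n$. The goal of this section is the following.

\begin{prop}\label{entropy}
We have $\mathcal E\le C$, $b\le C$ and $c\le V\le C$. In addition, $\sigma(g>1+C/n)\le\varepsilon_0$.
\end{prop}

We begin with some consequences of \eqref{BSa}. Applying \eqref{ent} to $F=n\log_+(r/g)$ gives $\int(1-g/r)_+d\bar S\le\mathcal E/n$. Since $\int g\,d\bar S=\rho\le r$, we deduce
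\begin{equation}\label{L1}
\int|g/r-1|\,d\bar S\le2\mathcal E/n\qquad\text{and}\qquad\rho\ge r(1-\mathcal E/n).
\end{equation}
Let $p<0$. Then $g^p\ge h^p-p\,h^{-q}at$ and $\int t\,dS=0$ yield $V\le\int g^pf\,d\sigma\le\Lambda r^p$. On the other hand, Jensen's inequality gives
\[
\log|S|=\int(\log f-q\log h)\,d\bar S-\Ent(\bar S)\ge-q\log\rho-\mathcal E,
\]
so that $V\ge\rho^pe^{-\mathcal E}\ge r^pe^{-\mathcal E}$. Therefore
\begin{equation}\label{vol}
e^{-\mathcal E}\le V\le\Lambda\qquad\text{and}\qquad\int|g-1|\,d\bar S\le C\mathcal E/n\qquad\text{if }p<0 .
\end{equation}

Put $z=\int X\,d\bar V=\frac{n+1}nx_0\in K$ and $g_z=h-z\cdot u\ge0$. The first lemma excludes bodies that are large in many directions.

\begin{lemma}\label{wide}
Let $p<0$, and let $C_1\ge1$ depend only on $\Lambda$. If for some $m>0$ the sets
\[
\{h\le C_1m\}\qquad\text{and}\qquad G=\{g_z\ge m,\ |X-z|\le C_1g_z\}
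\]
both have $\sigma$-measure at least $e^{-C_1q}$, then $m\le C$ and $V\ge e^{-Cq}$.
\end{lemma}
\begin{proof}
The first set gives $V\ge e^{-C_1q}(C_1m)^p$, so it is enough to bound $m$.

The convex hull $K'$ of the points $m(X(u)-z)/g_z(u)$, $u\in G$, lies in $(K-z)\cap C_1mB^n$, and $h_{K'}\ge m$ on $G$. For small $\kappa_0$, concentration implies $\int h_{K'}d\sigma\ge m/2$. By the Dvoretzky-Milman theorem (see \cite{AGM}), there is an integer $k$ with $cn\le k\le n/2$ such that at least half of the $k$-dimensional projections of $K'$ contain a ball of radius $m/4$. Kubota's formula gives $v_k\ge\frac12(m/4)^k$. If $m\ge4$, then \eqref{AF} and \eqref{vol} yield $\rho\le2(4/m)^{k/n}$.

We may thus assume that $m$ is so large that $2\rho\le s_0$. As $\int h\,d\bar S=\rho$, at least half of the mass of $S$ lies in $\{h\le2\rho\}$. By Lemma~\ref{small},
\[
e^{-C_1q}(C_1m)^p\le V\le|S|\le2\Lambda(2\rho)^{d/8}\le C^nm^{-k/9}.
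\]
For small $\kappa_0$ we have $q\le k/18$, and hence $m\le C$.
\end{proof}

Let $\E$ denote the integral with respect to the probability measure $\pi$ proportional to $h^p\sigma$. Note that $\Lambda^{-1}\le d\bar V/d\pi\le\Lambda$. We put $M^2=\E h^2$, and define the probability measure $d\omega=M^{-2}h^2d\pi$.

The local Brunn-Minkowski inequality (see \cite{KM,IM1}) states that
\[
d\,\Var_{\bar V}F\le\int h\,A^{-1}(\nabla F,\nabla F)\,d\bar V\qquad\text{for }F\in C^1(\sfe).
\]
Summing over the coordinates of $X$, we obtain
\begin{equation}\label{IM}
d\int|X-z|^2d\bar V\le\int h\,\tr A\,d\bar V .
\end{equation}

\begin{lemma}\label{coarse}
If $q\le5/2$, then $V\ge c$. If $q>5/2$, then
\begin{equation}\label{coarseeq}
V\ge e^{-Cq},\qquad M\le C,\qquad\E|X-x_0|^2\le C,\qquad a^2\le Cn/q .
\end{equation}
\end{lemma}
\begin{proof}
If $p\ge0$, then $V\ge\int h^pd\sigma\ge s_0/2$ by Lemma~\ref{small}. Let $p<0$. Integration by parts gives
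\[
\E(h\tr A)=(n+p)\E h^2-(p+1)\E|X|^2\qquad\text{and}\qquad(p+1)\E X=(n+p)\E(hu).
\]
Combining these identities, we have
\[
\E(h\tr A)=(n+p)\E(2hg_z-h^2)+(q-2)\big(\E|X-z|^2-|z|^2\big).
\]
By \eqref{IM}, $d\,\E|X-z|^2\le\Lambda^2\E(h\tr A)$. Hence for small $\kappa_0$,
\begin{equation}\label{IM2}
\frac d{2\Lambda^2}\E|X-z|^2+(q-2)|z|^2\le(n+p)\E(2hg_z-h^2)\qquad\text{if }q\ge2 .
\end{equation}
Using \eqref{IM2} and $g_z\le|X-z|$ if $q\ge2$, and $\E(h\tr A)\le nM^2$ if $q\le2$, we deduce
\begin{equation}\label{IM1}
\E|X-z|^2\le CM^2\qquad\text{and}\qquad(q-2)|z|^2\le CnM^2 .
\end{equation}

Suppose that $1<q\le5/2$. Since $h\ge(x\cdot u)_+$ for $x\in K$, we have
\begin{equation}\label{maxh}
\max h\le C\sqrt n\,v_1 .
\end{equation}
The Poincar\'e inequality gives $\|h\|_2\le Cv_1$, and so $\sigma(h\ge v_1/2)\ge c_1$ for an absolute $c_1>0$ by the Paley-Zygmund inequality. By \eqref{IM1}, $\int h^p|X-z|^2d\sigma\le Cv_1^{p+2}$. Markov's inequality then shows that $G_0=\{h\le Cv_1,\ |X-z|\le Cv_1\}$ has measure at least $1-c_1/4$ for a suitable $C$. Considering the points of $G_0\cap(-G_0)$ with $h\ge v_1/2$, and using $g_z(u)+g_z(-u)\ge h(u)$, we see that $g_z\ge v_1/4$ on a subset of $G_0$ of measure at least $c_1/4$. Thus Lemma~\ref{wide} applies with $m=v_1/4$.

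Suppose that $q>5/2$. The logarithmic Sobolev inequality gives
\begin{equation}\label{LS}
\Ent(\omega)\le\frac{q^2}{2dM^2}\,\E|\nabla h|^2,
\end{equation}
which is at most $Cq$ by \eqref{IM1}. According to \eqref{IM2} and \eqref{IM1},
\[
\int\frac{g_z}h\,d\omega\ge\frac12\qquad\text{and}\qquad\int\frac{|X-z|^2}{h^2}\,d\omega\le C .
\]
Hence $G_0=\{g_z\ge h/4,\ |X-z|\le Ch\}$ satisfies $\omega(G_0)\ge c$ for a suitable $C$. Let $4m$ be a median of $h$ with respect to the restriction of $\omega$ to $G_0$. By \eqref{ent}, both $G_0\cap\{h\le4m\}$ and $G_0\cap\{h\ge4m\}$ have $\sigma$-measure at least $e^{-Cq}$, so Lemma~\ref{wide} applies. Finally, $c\le\omega(h\le4m)\le16m^2/M^2$ gives $M\le C$, and \eqref{IM1} yields the rest of \eqref{coarseeq}.
\end{proof}

For large $q$ these bounds are too weak, and we improve them by means of the quantity
\[
J=\frac{q^2}n\,\E|\nabla g|^2 .
\]

\begin{lemma}\label{fine}
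If $q>5/2$, then $\mathcal E+b^2\le C$ and $J\le C(\kappa+n^{-1/2})$.
\end{lemma}
\begin{proof}
For small $\kappa_0$, \eqref{coarseeq} gives $V\ge e^{-n}$ and $b\le\sqrt n/2$. By Lemma~\ref{small},
\begin{equation}\label{negl}
\int_{\{h\le s_0\}}h^{-2}d\pi\le\Lambda e^{-n}.
\end{equation}
It follows that $M$, $\E h^{-1}$ and $\rho$ lie between $c$ and $C$. In particular, $d\bar S$ is comparable with $h^{-1}d\pi$ and with $h^{-3}d\omega$. On $\{h\le s_0\}$ we have $\log(d\bar S/d\sigma)\le Cq/h$, so this set contributes at most $1$ to $\Ent(\bar S)$. On its complement, $\bar S\le C\omega$. Therefore \eqref{LS} gives
\begin{equation}\label{step1}
\mathcal E\le C(1+\Ent(\omega))\le C(1+J+b^2).
\end{equation}

Next we claim that
\begin{equation}\label{step2}
b^2\le C(1+J).
\end{equation}
For $\varepsilon\in(0,1)$, put $\chi=(\varepsilon b+\sqrt n\,t)_+$. We apply $\int\nabla F\cdot\nabla t\,d\sigma=d\int Ft\,d\sigma$ to $F=h^{p+1}\chi$, use $\nabla h=\nabla g+a\nabla t$, and divide by $\sqrt n$. The result is
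\[
\E(\Gamma\chi)\le\E h+\sqrt{J\,\E\chi^2},\qquad\text{where}\quad\Gamma=\frac d{\sqrt n}\,ht+\frac{q-2}q\,b\,(1-t^2).
\]
If $t\ge0$, then $\Gamma\ge0$, and even $\Gamma\ge c(b+\chi)$ when $h\ge s_0$. If $t<0$ and $\chi>0$, then $\sqrt n|t|\le\varepsilon b$ and $\chi\le\varepsilon b$, and hence $\Gamma\chi\ge b\chi/7-\varepsilon^2b^2h$. Together with \eqref{negl}, this gives
\[
\E(\Gamma\chi)\ge c\,\E(b\chi+\chi^2)-C\varepsilon^2b^2-1,
\]
with constants independent of $\varepsilon$. Since $\int t\,d\bar S=0$, we have $\int\chi\,d\bar S\ge\varepsilon b$, and so $\E\chi\ge c\varepsilon b-1$ by \eqref{negl}. Consequently $c\varepsilon b^2\le C(\varepsilon^2b^2+b+1+J)$. Choosing $\varepsilon$ small proves \eqref{step2}.

If $q\le n^{1/4}$, then $J\le Cn^{-1/2}$ by \eqref{coarseeq}, and we are done. Let $q>n^{1/4}$. By the arithmetic-geometric mean inequality,
\[
\nu:=\tfrac1d\tr A-h^{-\kappa}=\tfrac1d\Delta g+g-h^{-\kappa}\ge0 .
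\]
As $|X-x_0|^2=g^2+|\nabla g|^2$ and $|z-x_0|=a/n$, \eqref{IM} yields
\[
\int|\nabla g|^2d\bar V\le\int\big(h(h^{-\kappa}-g)+g\,at\big)\,d\bar V+\Lambda\,\E(h\nu)+\frac{a^2}{n^2}.
\]
Here $\E(h\nu)=\E\,h(g-h^{-\kappa})+\frac{q-2}d\,\E(\nabla h\cdot\nabla g)$, and the last term is at most $\kappa\,\E(|\nabla g|^2+a|\nabla g|)$. Absorbing the gradient terms, and using $\int t\,d\bar S=0$ again, we arrive at
\begin{equation}\label{step3}
\E|\nabla g|^2\le C\kappa^2a^2+C\,\E\big(h|g-h^{-\kappa}|\big)+C\int|gh-1|\,a|t|\,d\bar S .
\end{equation}

Since $V\ge e^{-Cq}$, there is a constant $s_1$ such that $\int_{\{h\ge s_1\}}h^2d\pi\le e^{-q}$. With respect to $\pi$, both integrands on the right of \eqref{step3} are at most $Cn(h^{-1}+h^2)$. By \eqref{negl}, the set where $h\notin[s_0,s_1]$ therefore contributes at most $1/n$. Where $s_0\le h\le s_1$, we have
\[
|g-h^{-\kappa}|\le C(|g-1|+\kappa a|t|)\qquad\text{and}\qquad|gh-1|\le C|g-1|+a|t| .
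\]
Now $\int t^2d\bar S\le C\mathcal E/n$ by \eqref{ent} and \eqref{lin}. Hence \eqref{vol} and \eqref{step3} give
\[
\E|\nabla g|^2\le C\kappa^2a^2+C(1+a^2)\,\mathcal E/n .
\]
We multiply by $q^2/n$ and use $\kappa a^2\le C$. With \eqref{step1} and \eqref{step2}, we obtain $J\le C\kappa(b^2+\mathcal E)\le C\kappa(1+J)$. For small $\kappa_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{entropy}]
Let $q\le5/2$. Lemma~\ref{small} gives $\|\det A\|_2\le C$, and Lemma~\ref{coarse} and \eqref{AF} give $c\le V^{d/n}\le|S|\le C$. Thus $\mathcal E\le C$. By \eqref{AF} and \eqref{L1}, $v_1\le V\rho^{1-n}\le C$, and so $b\le C$ by \eqref{maxh}. We have $h\le C$ outside a set of measure $\varepsilon_0/2$, and there $\sigma\le C\bar S$. The last claim now follows from \eqref{L1} and Markov's inequality.

Let $q>5/2$. By Lemma~\ref{fine} and \eqref{vol}, only the last claim needs a proof. On $G=\{g\le1+2/q\}$ we have $h^q\le e^{2+qat}$, so $\int_G(h^q+h^{-p})\,d\sigma\le C$ by \eqref{lin}. The Cauchy-Schwarz inequality gives
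\begin{equation}\label{CS}
\Big(\int_G|F|\,d\sigma\Big)^2\le C\min\Big\{\E F^2,\ \int F^2d\bar S\Big\}
\end{equation}
for every $F$. By \eqref{vol}, $\bar S(g\le1+1/q)\ge1/2$, and hence $\sigma(g\le1+1/q)\ge c$ by \eqref{ent}. The function $\chi=\min\{1,(q(g-1)-1)_+\}$ satisfies $\|\nabla\chi\|_1\le C\sqrt{nJ}$ by \eqref{CS}. Cheeger's inequality yields
\[
\min\{\sigma(\chi=0),\,\sigma(\chi=1)\}\le C\sqrt J .
\]
As $J$ is small and $\sigma(\chi=0)\ge c$, we deduce $\sigma(G)\ge1-\varepsilon_0/2$. Finally, \eqref{CS} and \eqref{vol} show that $\sigma(G\cap\{g>1+T/n\})\le CT^{-1/2}$, and we take $T$ large.
\end{proof}

\section{Comparison with a ball}\label{secball}

\begin{prop}\label{ball}
If $K$ satisfies \eqref{pinch}, then
\[
\|g-1\|_\infty\le Cn^{-1/3},\qquad\int(g^{2n}+g^{-n})\,d\sigma\le C,\qquad qa\le C\sqrt n,\qquad c\le V\le C .
\]
\end{prop}
\begin{proof}
The arithmetic-geometric mean inequality gives $\frac1d\Delta g+g\ge h^{-\kappa}\ge1-\kappa(h-1)$. Since $\kappa a\le C/\sqrt n$ by Proposition~\ref{entropy}, Lemma~\ref{hyper} applies to $g$ with $F=\kappa a|t|$. In view of \eqref{BSa} and Proposition~\ref{entropy}, it only remains to prove that $g\ge1-Cn^{-1/3}$.

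First we show that $g\ge c$. Let $g(w)=\varepsilon$ be the minimum of $g$, and let $\Omega=L\cap w^\bot$. A section through the centroid has at least $\exp(-1)$ times the volume of any parallel section (Fradelizi \cite{Fra}). As $L\subset2B^n$, this gives $|\Omega|\ge c|L|$. The function $\psi(y)=\max\{s:\,y+sw\in L\}$ is concave on $\Omega$, with values in $[0,\varepsilon]$. For $y\in\frac12\Omega$, the tangent plane at $y+\psi(y)w$ meets $\R w$ at height
\[
\psi(y)-y\cdot D\psi(y)\le2\psi(y)-\psi(2y)\le2\varepsilon .
\]
Therefore $S(g\le2\varepsilon)\ge c\,2^{-d}/n$. On the other hand, $\|\det A\|_2\le C^n$ by Lemma~\ref{small}, and $\sigma(g\le2\varepsilon)\le C(2\varepsilon)^n$ by \eqref{BSa}. Thus $S(g\le2\varepsilon)\le C^n\varepsilon^{n/2}$, and $\varepsilon\ge c$ follows.

Let $\gamma$ be the gauge function of $L$; that is, the support function of its polar. Then $\gamma\ge1/2$ and $|D\gamma|\le C$ on $\sfe$. Put $Y=Dg$. The map $u\mapsto v=Y/|Y|$ is a diffeomorphism of $\sfe$ that carries $g|Y|^{-n}dS$ to $\sigma$, and we use it to regard $g$, $h$ and $A$ as functions of $v$. We have $D\gamma(v)=u/g$, and hence
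\[
\frac1{g\gamma}=\Big(1+\frac{|\nabla\gamma|^2}{\gamma^2}\Big)^{1/2}\qquad\text{and}\qquad\frac hg=1+x_0\cdot(\gamma v+\nabla\gamma).
\]
The curvatures of a body and its polar are related by $(g\gamma)^{n+1}\det A\,\det(\nabla^2\gamma+\gamma I)=1$ (see Hug \cite{Hug}). Therefore
\[
\det(\nabla^2\gamma+\gamma I)\ge\Lambda^{-1}(g\gamma)^{-(n+1-q)}\,\gamma^{-q}\,(h/g)^q .
\]
Since $\frac1d\tr B\ge1+\frac1d\log\det B$ for a positive definite $d\times d$ matrix $B$, we deduce
\[
\tfrac1d\Delta\gamma+(1+\kappa)(\gamma-1)\ge c|\nabla\gamma|^2-\frac Cn-\kappa\log_+\frac gh .
\]

Put $\Theta=1+\log_+(g/h)$. By Lemma~\ref{small}, the set of $v$ with $h\le s$ has measure at most $C^ns^{d/8}$ for $s\le s_0$. Hence $\|\Theta\|_{40n}\le C$ as a function of $v$. Distinguishing whether $h/g\ge1/2$ or not, we see that
\[
\kappa\log_+\frac gh\le2\kappa\,\Theta\,\Big|\frac hg-1\Big|\le\frac{C\Theta}{\sqrt n}\big(|e\cdot v|+|\nabla\gamma|\big).
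\]
It follows that
\begin{equation}\label{polar}
\tfrac1d\Delta\gamma+(1+\kappa)(\gamma-1)\ge c|\nabla\gamma|^2-F,\qquad\text{where}\quad F=\frac{C\Theta^2}n+\frac{C\Theta\,|e\cdot v|}{\sqrt n},
\end{equation}
and $\|F\|_s\le C\sqrt s/n$ for $2\le s\le20n$.

We have $\int\gamma^{-n}d\sigma=V\ge c$. As the radial function of $L$ does not exceed its support function, we also have $\int\gamma^{-2n}d\sigma\le C$. Thus $\sigma(\gamma\le1+C/n)\ge c$ by the Paley-Zygmund inequality, and the Poincar\'e inequality gives
\[
\int(\gamma-1)\,d\sigma\le\frac Cn+\frac{C\|\nabla\gamma\|_2}{\sqrt n}.
\]
Integrating \eqref{polar}, we now obtain $\|\nabla\gamma\|_2^2\le C/n$. Hence $\gamma$ has mean at most $1+C/n$ and variance at most $C/n^2$. By Chebyshev's inequality, Lemma~\ref{hyper} applies to $\gamma$. It gives $\gamma\le1+Cn^{-1/3}$, which is the required lower bound for $g$.
\end{proof}

\section{The second variation of the volume}\label{secgap}

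For $\psi\in C^2(\sfe)$, put $\mathcal L\psi=\tr\big(A^{-1}(\nabla^2\psi+\psi I)\big)$. This operator is symmetric with respect to $S$, and
\[
Q(\psi):=-\int\psi\,\mathcal L\psi\,dS=\int\big(A^{-1}(\nabla\psi,\nabla\psi)-\psi^2\tr A^{-1}\big)\,dS .
\]
Minkowski's second inequality says that $Q(\psi)\ge0$ if $\int\psi\,dS=0$. To improve it, we use the following case of Milman's theorem \cite{MilD} that concentration implies isoperimetry on convex domains.

\begin{lemma}[Milman]\label{milman}
Let $\lambda$ be the uniform probability measure on a convex body with $C^2$ boundary. Suppose that for every $1$-Lipschitz $F$ there is $m_F$ such that $\lambda(|F-m_F|\ge s)\le C_1e^{-\theta s^2}$ for all $s>0$. Then every Lipschitz $F$ satisfies
\[
\Var_\lambda F+\int F^2\log\frac{F^2}{\int F^2d\lambda}\,d\lambda\le\frac{C_2}\theta\int|DF|^2d\lambda,
\]
where $C_2$ depends only on $C_1$.
\end{lemma}

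\begin{prop}\label{gap}
Let $L$ be of class $C^{2,\alpha}_+$ with $1/2\le g\le2$ and $c\le V\le C$, and assume that $\int\big(g^{2n}+g^{-n}+(\det A)^2\big)d\sigma\le C$. Then for every $\psi\in C^2(\sfe)$ with $\int\psi\,dS=0$,
\[
Q(\psi)\ge c\,n\,\min_{y\in\R^n}\int(\psi-y\cdot u)^2\,dS .
\]
\end{prop}
\begin{proof}
We identify $\partial L$ with $\sfe$ via the Gau{\ss} map. Let $\lambda$ be the uniform probability measure on $L$, let $\gamma$ be the gauge function of $L$, and put $\hat x=x/\gamma(x)$. The image of $\lambda$ under $x\mapsto\hat x$ is $g\,dS/V$.

Let $U\in C^2(L)$ be harmonic in ${\rm int}\,L$ with normal derivative $\psi$, and put $W=DU$ and $H=\int|DW|^2d\lambda$. Reilly's formula (see \cite{KM}) reads
\[
\int_L|D^2U|^2dx=\int_{\partial L}\Big(2\,\nabla_{\partial L}U\cdot\nabla_{\partial L}\psi-{\rm II}(\nabla_{\partial L}U,\nabla_{\partial L}U)-\psi^2\tr{\rm II}\Big),
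\]
where ${\rm II}=A^{-1}$ and $\nabla_{\partial L}\psi=A^{-1}\nabla\psi$. Completing the square gives $H\le nQ(\psi)/V$. Subtracting a linear function from $U$ and $\psi$ changes neither $H$ nor $Q(\psi)$, so we may assume $\int W\,d\lambda=o$. It is then enough to prove
\begin{equation}\label{trace}
P:=\int\psi^2dS\le CH/n^2 .
\end{equation}

The map $x\mapsto|x|\,x/\gamma(x)$ from $B^n$ to $L$ is $C$-Lipschitz. Under this map, $\lambda$ is the image of the measure with density $\gamma(x/|x|)^{-n}/V$ with respect to the uniform probability measure on $B^n$. This density is bounded in $L_2$, because $\int\gamma^{-2n}d\sigma\le\int g^{2n}d\sigma\le C$. By the Cauchy-Schwarz inequality and concentration on $B^n$, Lemma~\ref{milman} applies with $\theta=cn$. In particular,
\begin{equation}\label{Wa}
\int|W|^2d\lambda\le CH/n .
\end{equation}

Put $N=\gamma D\gamma$ and $\delta(x)=|N(\hat x)-\hat x|$. Then $|N-x|\le\delta\le C$ on $L$. On $\partial L$ we have $N=u/g$, so $\delta^2=g^{-2}+|x|^2-2$. Hence $e^{cn\delta^2}\le1+g^{-n/2}+|x|^n$ on $\partial L$ for a small $c$. Now
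\[
\int g^{-n/2}dS\le\|\det A\|_2\Big(\int g^{-n}d\sigma\Big)^{1/2}\le C\qquad\text{and}\qquad\int|x|^ng\,dS=\int\gamma^{-2n}d\sigma\le C .
\]
Thus $\int e^{cn\delta^2}d\lambda\le C$. We apply the first inequality in \eqref{ent} to $F=cn\delta^2$, with $\lambda$ in place of $\sigma$ and with $\mu$ proportional to $|W|^2\lambda$. By Lemma~\ref{milman} and \eqref{Wa}, it gives
\begin{equation}\label{Wb}
\int\delta^2|W|^2d\lambda\le CH/n^2 .
\end{equation}

Hardy's inequality states that $\int_0^1F^2s^{n-1}ds\le4n^{-2}\int_0^1(F')^2s^{n+1}ds$ if $F(1)=0$. Applied along the rays, it gives $\int|W(x)-W(\hat x)|^2d\lambda\le CH/n^2$. Since $W\cdot N=\psi/g$ on $\partial L$, we deduce from this and \eqref{Wb} that
\begin{equation}\label{Wc}
\int\delta^2|W|^2dS\le CH/n^2\qquad\text{and}\qquad\int(W\cdot N)^2d\lambda\le CP+CH/n^2 .
\end{equation}

Let $2\le k\le n$. As ${\rm div}\,W=0$, the divergence theorem for the field $\gamma^k(W\cdot x)W$ gives
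\begin{equation}\label{div}
\frac nV\int\psi\,(W\cdot x)\,dS=\int\Big(\gamma^k|W|^2+\gamma^kD^2U(W,x)+k\gamma^{k-2}(W\cdot N)(W\cdot x)\Big)d\lambda .
\end{equation}
By \eqref{Wc}, the left-hand side is at least $cnP-C\sqrt{PH}$. The function $\zeta=(1-\gamma^{k+2})/(k+2)$ vanishes on $\partial L$ and satisfies $D\zeta=-\gamma^kN$. Since ${\rm div}(D^2U\,W)=|DW|^2$, we have
\[
\int\gamma^kD^2U(W,N)\,d\lambda=\int\zeta\,|DW|^2d\lambda\le H/k .
\]
By \eqref{Wb}, replacing $N$ with $x$ in the first integral changes it by at most $CH/n$. We estimate the two other terms of \eqref{div} by \eqref{Wa}, \eqref{Wb} and \eqref{Wc}, and obtain
\[
cnP\le C\sqrt{PH}+CH/k+CkP .
\]
Taking $k$ to be a small constant multiple of $n$ proves \eqref{trace}.
\end{proof}

\section{The proof of Theorems~\ref{main} and \ref{mainO}}\label{secproof}

Let $f$ and $\varphi$ be as in Theorem~\ref{mainO}, with $f\in C^\alpha$ for some $\alpha\in(0,1)$. For a unit vector $w$,
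\[
D^2Z_f(\xi)(w,w)\ge\Lambda^{-1}\int(w\cdot u)^2\cosh(\xi\cdot u)\,d\sigma\ge\frac1{\Lambda n}.
\]
It follows that
\begin{equation}\label{xi}
|\xi-\xi_f|\le\Lambda n\,|DZ_f(\xi)|\quad\text{for all }\xi,\qquad\text{and in particular}\quad|\xi_f|\le\Lambda^2\sqrt n .
\end{equation}

Let $h$ be a classical solution of \eqref{Orlicz}. By \eqref{phicond}, $\Lambda^{-2}\le h^q\det A\le\Lambda^2$. After a dilation by a factor $1+O(1/n)$, the body satisfies \eqref{pinch} with $\Lambda^4$ in place of $\Lambda$. Such a dilation only changes the constants in Proposition~\ref{ball}, so that proposition holds for $K$ itself. As $o\in K$, we also have $a\le2$.

We first locate the centroid, and claim that
\begin{equation}\label{tilt}
\big\|\varphi(h)^{-1}-e^{-qat}\big\|_2\le C\kappa .
\end{equation}
Put $\eta=\Phi(h)-qat$ and $\Xi=n|g-1|+nt^2$. We have $\int e^{c\,\Xi}d\sigma\le C$ and $\|e^{-qat}\|_4\le C$ by Proposition~\ref{ball} and \eqref{lin}. Where $h\ge1/2$, Taylor's formula and \eqref{phicond} give $|\eta|\le C\kappa\Xi$. There the function in \eqref{tilt} is bounded by $C\kappa\Xi\,e^{C\kappa\Xi}e^{-qat}$, whose $L_2$ norm is at most $C\kappa$ for small $\kappa_0$.

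If the set $\{h<1/2\}$ is not empty, then $a\ge1/3$, and so $q\le C\sqrt n$. This set lies in $\{t\le-1/6\}$, and has measure at most $e^{-cn}$. On it $|\eta|\le Cq/h$, so the function in \eqref{tilt} is bounded by $Cq\,e^{2q}h^{-q-1}$. The $L_4$ norm of this bound is at most $qe^{C\sqrt n}$ by Lemma~\ref{small}. H\"older's inequality completes the proof of \eqref{tilt}.

Since $\int u\,f\varphi(h)^{-1}d\sigma=\int u\,dS=o$, \eqref{tilt} gives $|DZ_f(qx_0)|\le C\kappa/\sqrt n$. By \eqref{xi}, $|x_0-\xi_f/q|\le C/\sqrt n$. Together with Proposition~\ref{ball}, this yields a constant $C_*\ge1$ such that
\begin{equation}\label{apriori}
\big|h(u)-1-\xi_f\cdot u/q\big|\le C_*n^{-1/3}\qquad\text{for all }u\in\sfe .
\end{equation}
This is (iii). Evaluating at $u=-\xi_f/|\xi_f|$ and using $h>0$, we obtain (ii).

To prove (i), assume that $|\xi_f|\le(1-2C_*n^{-1/3})q$. Then every classical solution satisfies
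\begin{equation}\label{C0}
n^{-1/3}\le h\le3 .
\end{equation}
By Caffarelli's estimates \cite{Caf}, the classical solutions are bounded in $C^{2,\alpha}$, and their matrices $A$ are uniformly positive definite. These last bounds may depend on $n$, $\alpha$ and $\|f\|_{C^\alpha}$.

We claim that the linearized operator $\mathcal L+\Phi'(h)$ is injective at every classical solution. Consider its quadratic form
\[
B(\psi)=Q(\psi)-\int\Phi'(h)\,\psi^2dS .
\]
Let $\mathcal N$ be the $(n+1)$-dimensional space spanned by $h$ and the linear functions. Since $Q(sh+y\cdot u)=-d\,s^2V$ and $\Phi'>0$, the form $B$ is negative definite on $\mathcal N$. Let $\mathcal P$ be the space of $\psi\in C^2$ with $\int\psi\,dS=0$ and $\int\psi u\,dS=o$. By \eqref{tilt}, $\|\det A\|_2\le C$, so Proposition~\ref{gap} applies and gives
\[
B(\psi)\ge\Big(cn-\frac{\Lambda q}{\min h}\Big)\int\psi^2dS\qquad\text{for }\psi\in\mathcal P .
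\]
If $|\xi_f|\le q/2$, then $q/\min h\le4\kappa_0n$ by \eqref{apriori}. If $|\xi_f|>q/2$, then $q/\min h\le2\Lambda^2n^{5/6}$ by \eqref{xi} and \eqref{C0}. In both cases $B$ is positive definite on $\mathcal P$.

As $\mathcal P$ has codimension $n+1$, every $\psi$ can be written as $\psi_++\psi_-$ with $\psi_+\in\mathcal P$ and $\psi_-\in\mathcal N$. If $\psi$ lies in the kernel, then testing with $\psi_+-\psi_-$ gives $B(\psi_+)=B(\psi_-)$, and hence $\psi=0$. This proves the claim. By Schauder theory, the linearized operator is an isomorphism from $C^{2,\alpha/2}$ to $C^{\alpha/2}$.

For $\tau\in[0,1]$, put
\[
f_\tau=1-\tau+\tau f\qquad\text{and}\qquad\varphi_\tau(s)=\varphi(s)^\tau s^{(1-\tau)q}.
\]
These data satisfy the hypotheses of Theorem~\ref{mainO} with the same $\Lambda$ and $p$. Moreover, $Z_{f_\tau}=(1-\tau)Z_1+\tau Z_f$, where $Z_1$ is a strictly increasing function of $|\xi|$. Comparing the values at $\xi_{f_\tau}$ and $\xi_f$ shows that $|\xi_{f_\tau}|\le|\xi_f|$. Thus everything proved above holds uniformly in $\tau$.

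It follows that the set of pairs $(\tau,h)$, where $h$ is a classical solution for $(f_\tau,\varphi_\tau)$, is compact in $[0,1]\times C^{2,\alpha/2}$. By the implicit function theorem, its projection to $[0,1]$ is a local homeomorphism. Hence the number of classical solutions does not depend on $\tau$. For $\tau=0$ the equation is $h^{1-p}\det(\nabla^2h+hI)=1$ with $-n<p<1$, and its only classical solution is $h\equiv1$ by \cite{BCD}. This proves (i), and completes the proof of Theorems~\ref{mainO} and \ref{main}.\hfill Q.E.D.

\begin{proof}[Proof of Corollary~\ref{cor}]
In (i) we have $\xi_f=o$ in the first case, and $|\xi_f|\le q/2$ by \eqref{xi} in the second. Thus Theorem~\ref{main} (i) applies, and the invariance follows from uniqueness.

For (ii), take $f(u)=1+(1-\Lambda^{-1})\tanh(\sqrt n\,u_1)$. Then $|DZ_f(o)|\ge c/\sqrt n$, while $D^2Z_f\le(C/n)I$ on $\sqrt n\,B^n$ by \eqref{lin}. Therefore $|\xi_f|\ge c\sqrt n$, and Theorem~\ref{main} (ii) applies if $c'$ is small.
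\end{proof}

\end{document}
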